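\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ua}{\underline{a}}
\newcommand{\oa}{\overline{a}}
\DeclareMathOperator*{\osc}{osc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Exceptional sets for restricted projections]{A minimum principle for branching functions, and exceptional sets for restricted projections in $\RR^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\gamma$ be a non-degenerate $C^{n-1}$ curve in $\RR^n$, and let $Z\subset\RR^n$ be analytic with Hausdorff dimension $t$. For $0<s\le1$ with $s<t$, we show that the set of $\theta$ with $\mathcal H^s(Z\cdot\gamma(\theta))=0$ has dimension at most $\max\{2s-t,\frac{ns-t}{2n-3},0\}$. In $\RR^3$ this is sharp for all $s$ and $t$, including the positive length endpoint $s=1$. In every dimension it gives the sharp planar bound $2s-t$ for $s\ge 2t/3$, and for $n\geq 3$ this range is optimal. The main tool is a minimum principle for submodular functions of $n$ scales.
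\end{abstract}

\maketitle

\section{Introduction}
Marstrand \cite{Mar} showed that a typical projection of a planar Borel set of Hausdorff dimension $t$ has dimension $\min(t,1)$, and has positive length if $t>1$. The directions where the dimension falls below $s<\min(t,1)$ have dimension at most $s$ (Kaufman \cite{Ka}), and the directions of zero length have dimension at most $2-t$ (Falconer \cite{Fa}). Building on work of Orponen and Shmerkin \cite{OS}, Ren and Wang \cite{RW} found the optimal form of Kaufman's bound.

\begin{thm}[Ren--Wang]\label{planar}
If $Z\subset\RR^2$ is Borel, $\dim Z=t$ and $0\le s\le\min(t,1)$, then $\dim\{v\in S^1\colon\dim(Z\cdot v)<s\}\le\max\{2s-t,0\}$.
\end{thm}

We study this question in $\RR^n$, with the directions confined to a curve. A $C^{n-1}$ curve $\gamma\colon I\to\RR^n$ on a compact interval is \emph{non-degenerate} if $\gamma,\gamma',\dots,\gamma^{(n-1)}$ span $\RR^n$ at every point. For analytic $Z\subset\RR^n$ put $t=\dim Z$ and
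\[
\Theta_s(Z)=\{\theta\in I\colon \mathcal H^s(Z\cdot\gamma(\theta))=0\}.
\]
This set contains $\{\theta\colon\dim(Z\cdot\gamma(\theta))<s\}$.

The problem was posed in $\RR^3$ by F\"assler and Orponen \cite{FO}, and a model curve was treated in \cite{KOV}. Pramanik, Yang and Zahl \cite{PYZ} proved the Kaufman-type bound $s$ for the dimension of $\{\theta\colon\dim(Z\cdot\gamma(\theta))<s\}$. Gan, Guth and Maldague \cite{GGM} proved the bound $\max\{1+(s-t)/2,0\}$; see \cite{Xie} for a Furstenberg version. Harris \cite{Ha} showed that $\dim\Theta_1(Z)\le(3-t)/2$ for the model curve. Green, Harris, Ou, Ren and Tammen \cite{GHORT} conjectured the bound $\max\{(3s-t)/2,0\}$. For smooth curves in $\RR^n$, the almost everywhere statements are due to Gan, Guo and Wang \cite{GGW} (dimension) and Jeon and Oh \cite{JO} (measure), and the Kaufman-type bound is due to Zahl \cite{Za}. Our main result is the following.

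\begin{thm}\label{main}
Let $n\ge2$, let $\gamma\colon I\to\RR^n$ be a non-degenerate $C^{n-1}$ curve, and let $Z\subset\RR^n$ be analytic with $\dim Z=t$. If $0<s\le1$ and $s<t$, then
\begin{equation}\label{mainBd}
\dim\Theta_s(Z)\le\max\Big\{2s-t,\ \frac{ns-t}{2n-3},\ 0\Big\}.
\end{equation}
In particular, if $n=3$ and $t>1$, then $Z\cdot\gamma(\theta)$ has positive length outside a set of $\theta$ of dimension at most $\max\{2-t,\,1-t/3\}$.
\end{thm}

The right side of \eqref{mainBd} is always less than $s$. For $n=3$ it equals $\max\{2s-t,s-t/3,0\}$, which is sharp for all $s$ and $t$, and is stronger than the conjecture of \cite{GHORT}. For every $n$ and $s\ge2t/3$ it equals $2s-t$, which is sharp for every curve. For $n\ge3$ the bound of Theorem \ref{planar} can fail whenever $t/3<s<2t/3$. The examples are in Appendix \ref{app}. When $n\ge4$ and $s<2t/3$, the method gives more than \eqref{mainBd}. We record two instances.

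\begin{thm}\label{further}
Let $\gamma$, $Z$ and $t$ be as in Theorem \ref{main}.
\begin{enumerate}
\item[(a)] If $n=4$ and $t/4\le s<\min\{7t,12+t\}/16$, then $\dim\Theta_s(Z)\le(4s-t)/6$. This is sharp.
\item[(b)] If $t\ge3$, then $\dim\Theta_1(Z)\le C(\log\log t/\log t)^2$, where $C$ is absolute.
\end{enumerate}
\end{thm}

For $n\ge4$ and $s<2t/3$ we do not determine the optimal bound in general, and we do not claim that (b) is sharp.

\subsection{A minimum principle for branching functions}
Let $N\subset\{0,\dots,n-1\}$ be a set of consecutive indices. The \emph{gaps} of $b\in\RR^N$ are the numbers $\Delta_ib=b_{i-1}-b_i$, and $\Delta(b)$ is the largest gap. We write $\vee$ and $\wedge$ for the coordinatewise maximum and minimum. A triple $(g,g',\sigma)\in[0,1]^3$ is \emph{forbidden} if $g'>0$, $\sigma>0$ and $g<\min(1,g'+\sigma)$.

\begin{defn}\label{profile}
Let $G$ be a function on a product of closed intervals in $\RR^N$, and let $h$ be a function on an interval $\mathcal T$, whose points we call times. The pair $(G,h)$ is a \emph{profile} if the following hold for some positive function $\eps_*$ on the forbidden triples.
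\begin{enumerate}
\item[(P1)] $G$ and $h$ are non-decreasing and $1$-Lipschitz in each variable.
\item[(P2)] $G$ is submodular: $G(b\vee c)+G(b\wedge c)\le G(b)+G(c)$.
\item[(P3)] Let $S$ be a square in the domain, with sides of length $r$ parallel to $\e_{i-1}$ and $\e_i$. Let $a$ be the value of $\Delta_i$ at its center. If $[a,a+r]\subset\operatorname{int}\mathcal T$ and all other gaps are less than $a$ on $S$, then for every forbidden triple,
\[
\osc_{b\in S}\big(G(b)-gb_{i-1}-g'b_i\big)+\osc_{x\in[a,a+r]}\big(h(x)-\sigma x\big)\ge\eps_*(g,g',\sigma)\,r.
\]
\end{enumerate}
When $0\in N$, a value of the coordinate $b_0$ is a \emph{wall} if
\begin{equation}\label{wall}
G(b+r\e_1)-G(b)\le r-\big(h(a)-h(a-r)\big)
\end{equation}
whenever $b_0$ has this value, $r>0$, $\Delta_1b=a$, $\Delta(b+r\e_1)=a-r$, and both sides are defined.
\end{defn}

\begin{defn}
If $z^-\le z^+$ have all gaps at most $a$, the \emph{$a$-path} from $z^-$ to $z^+$ is
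\[
z(\tau)=\big((\tau-ia)_{i\in N}\vee z^-\big)\wedge z^+,\qquad\tau\in\RR.
\]
A vector $b$ is \emph{unimodal above $a$} if for each $a'\ge a$, the set $\{i\colon\Delta_ib>a'\}$ is empty or consists of consecutive indices. Its \emph{base} $\B(b,a)$ is the $a$-path between the \emph{ends}
\[
b_i^-=\min_{l\ge i}\big(b_l+(l-i)a\big),\qquad b_i^+=\max_{l\le i}\big(b_l-(i-l)a\big).
\]
\end{defn}

Fix $0<\alpha<1$, write $\mu_i=1-\lambda_i$, and put
\[
S_q(u)=\sum_{i\ge0}\big(u-i(1-\alpha)\big)_++\sum_{i=1}^q(u-i\alpha)_+.
\]

\begin{defn}\label{adm}
A vector $\lambda=(\lambda_0,\dots,\lambda_{n-1})\in[0,1]^n$ is \emph{$\alpha$-admissible} if its gaps lie in $[0,\alpha]$, and for all indices $j<k$ there are $u,v\ge0$ with $u+v=(1-\alpha)(k-j)$ such that
\begin{align}
S_{k^*-k}(u)&\le\sum_{i=j}^{k^*}\big(\min(i,k)-j\big)\lambda_i\qquad(k\le k^*\le n-1),\label{A1}\\
S_{j-j^*}(v)&\le\sum_{i=j^*}^{k}\big(k-\max(i,j)\big)\mu_i\qquad(0\le j^*\le j).\label{A2}
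\end{align}
\end{defn}

\begin{thm}\label{MP}
Let $\lambda$ be $\alpha$-admissible, let $(G,h)$ be a profile, and put $E(b)=G(b)-\sum_{i\in N}\lambda_ib_i$. Let $b$ be unimodal above $a_0$, with $\B(b,a_0)$ in the domain of $G$. Suppose that
\begin{equation}\label{frost}
h(a)-h(a_0)\ge\alpha(a-a_0)\qquad\text{for }a_0\le a\le\Delta(b).
\end{equation}
\begin{enumerate}
\item[(i)] We have $E(b)\ge\min_{\B(b,a_0)}E$.
\item[(ii)] If also $\lambda_0=1$, $b_0$ is a wall, and $\Delta_ib\le a_0$ for $i\ge2$, then $E(b)\ge E(b^+)$.
\end{enumerate}
\end{thm}

\noindent\emph{Remarks.}
\begin{enumerate}
\item[\bf1.] Branching functions of one scale are central to \cite{OS,RW}. The use of a submodular branching function of several scales follows Cohen, Pohoata and Zakharov \cite{CPZ}.
\item[\bf2.] When $n=2$ and $G$ is a sum of functions of one variable, (P3) is a sumset condition on the derivatives. In that case (i) is a continuous relative of Mann's theorem \cite{Mann} on Schnirelmann density.
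\end{enumerate}

\subsection{From the minimum principle to restricted projections}
Theorems \ref{main} and \ref{further} follow from the next statement, applied to the vectors constructed in Appendix \ref{app}.

\begin{prop}\label{crit}
Let $\gamma$ and $Z$ be as in Theorem \ref{main}. If $\lambda$ is $\alpha$-admissible, $\lambda_0=s>0$ and $\dim Z>\sum_i\lambda_i$, then $\dim\Theta_s(Z)\le\alpha$.
\end{prop}

To prove it, we place Frostman measures on $Z$ and $\Theta_s(Z)$. Roughly speaking, $\delta^{G(b)}$ is the mass of a typical set on which $\zeta\cdot\gamma^{(i)}(\theta)$ is known to precision $\delta^{b_i}$ for each $i$, and $\delta^{h(a)}$ is the mass of a typical interval of directions of length $\delta^a$. Each square in (P3) describes a planar projection problem, so (P3) comes from \cite{RW}. Projections of zero length produce a wall. We then apply Theorem \ref{MP} at $b=(1,0,\dots,0)$.

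\subsection{Proof sketch of Theorem \ref{MP}}
We first treat linear $h$, by showing that an extremal profile would be affine. This also gives (i) for constant $\lambda$. We then move $\lambda$ along a segment. If (i) ever ceased to hold, there would be a first $\lambda$ for which it is true but has a non-trivial case of equality.

In that case we shorten the time interval at both ends, keeping \eqref{frost}, and move $b$ and the two ends of its base inwards. Lemma \ref{corner} bounds from below the growth of $E$ on the base, and Lemma \ref{apex} bounds from above its growth at $b$. Admissibility says that the first rate is the larger one. So (i) fails for this $\lambda$, which is a contradiction.

\subsection{Notation}
Coordinates are numbered from $0$. The vectors $\e_i$ are the standard basis, $\one_{N}=\sum_{i\in N}\e_i$, and $\one=(1,\dots,1)$. We write $x_+=\max(x,0)$. Implicit constants in $\lesssim$ do not depend on the scale $\delta$.

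\section{From Theorem \ref{MP} to Proposition \ref{crit}}
We use the discretized Furstenberg estimate \cite[Theorem 4.1]{RW}, in the dual form stated in \cite[Section 1.2]{OPY}. A $(\rho,t,C)$-set is a non-empty set $P$ with $|P\cap B(x,r)|_\rho\le Cr^t|P|_\rho$ for $r\ge\rho$, where $|\cdot|_\rho$ is the covering number.

\begin{thm}[Ren--Wang]\label{RWthm}
Let $0<\sigma\le1$, $0<t'\le2$ and $\beta<\min\{t',(t'+\sigma)/2,1\}$. There is $\eps>0$ such that the following holds for small $\rho$. Suppose each line of a bounded $(\rho,t',\rho^{-\eps})$-set of lines meets a $(\rho,\sigma,\rho^{-\eps})$-set of at least $M$ dyadic $\rho$-squares in $[-1,1]^2$. Then there are at least $\rho^{-\beta}M$ squares in total.
\end{thm}

After decreasing $\eps$, this implies the following.
\begin{itemize}
\item[($\ast$)] Let $\nu'$ and $\PP'$ be measures on fixed bounded subsets of $\RR$ and $\RR^2$, which give each ball of radius $r\ge\rho$ mass at most $\rho^{-\eps}r^\sigma$ and $\rho^{-\eps}r^{t'}$ respectively. If $(\nu'\times\PP')(X')\ge\rho^\eps$, then $|\{p+xp'\colon(x,p,p')\in X'\}|_\rho\ge\rho^{-\beta}$ for some $x$.
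\end{itemize}
Indeed, keep in each $\rho$-interval one $x$ whose section of $X'$ has nearly maximal mass. Pigeonhole so that the intervals have comparable masses, and likewise the $\rho$-squares. Then apply Theorem \ref{RWthm}, with a slightly larger $\beta$, to those lines $x\mapsto p+xp'$ which are paired with a $\rho^{O(\eps)}$ fraction of the intervals.

\subsection{Initial discretization}
Suppose Proposition \ref{crit} fails. We may take $Z$ compact, carrying a probability measure $\PP$ with $\PP(B(\zeta,r))\lesssim r^{t_0}$ for some $t_0>\sum\lambda_i$. Then $\Theta_s(Z)$ is a $G_\delta$ set, so it carries a probability measure $\nu$ with $\nu(J)\lesssim|J|^\alpha$.

We may assume that $I$ is short and, after a linear change of variables, that $\gamma^{(i)}=\e_i$ at one point of $I$. Let $\gamma_i(\theta)$ be the vector in $\operatorname{span}\{\gamma,\dots,\gamma^{(i)}\}$ whose coordinates $0,\dots,i$ are $0,\dots,0,1$. Then $\gamma_{n-1}=\e_{n-1}$, and $\gamma_i'=\omega_i\gamma_{i+1}$ for $i\le n-2$, with $\omega_i\sim1$ continuous. Put $\pi_\theta\zeta=\gamma_0(\theta)\cdot\zeta$, a non-zero multiple of $\gamma(\theta)\cdot\zeta$. Repeated integration gives
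\begin{equation}\label{frame}
\gamma_i(\theta)=\gamma_i(\theta_0)+\Big(\int_{\theta_0}^\theta\omega_i\Big)\gamma_{i+1}(\theta_0)+\sum_{l\ge i+2}O(|\theta-\theta_0|^{l-i})\,\gamma_l(\theta_0).
\end{equation}
For $b\in\RR^n$ let $\|\zeta\|_{\theta,b}=\max_i\delta^{-b_i}|\gamma_i(\theta)\cdot\zeta|$, with unit ball $B_\theta(b)$. By \eqref{frame},
\begin{equation}\label{compare}
\|\cdot\|_{\theta,b}\sim\|\cdot\|_{\theta_0,b}\qquad\text{if }|\theta-\theta_0|\lesssim\delta^a\text{ and }\Delta(b)\le a.
\end{equation}
Let $I_a(\theta)$ be the largest dyadic interval of length at most $\delta^a$ containing $\theta$. In each dyadic interval $J$ that meets $I$, fix a point $\theta_J\in J\cap I$.

\begin{lem}\label{limit}
Let $\delta\to0$ along a sequence, and let $X_\delta\subset I\times Z$ be Borel sets with $(\nu\times\PP)(X_\delta)\ge\delta^{o(1)}$. After passing to a subsequence and to subsets obeying the same bound, there is a profile $(G,h)$ on $\RR^n$, with $\mathcal T=[0,\infty)$, such that uniformly for $(\theta,\zeta)\in X_\delta$,
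\begin{equation}\label{masses}
\PP(\zeta+B_\theta(b))=\delta^{G(b)+o(1)},\qquad\nu(I_a(\theta))=\delta^{h(a)+o(1)}.
\end{equation}
Moreover $G(0)=h(0)=0$, and $G(\tau\one)\ge t_0\tau$ and $h(a)\ge\alpha a$ for $\tau,a\geq0$.
\end{lem}

\begin{proof}
Given $\theta$ and $b$, cut $\RR^n$ into dyadic cells of side about $\delta^{b_i}$ in the coordinate $\gamma_i(\theta)\cdot\zeta$. Discard the pairs $(\theta,\zeta)$ whose cell has mass below $\delta^{C_b}$, with $C_b$ large, or below $\delta^\eps$ times the mass of the nearby cells. These pairs have measure $O(\delta^\eps)$. Pigeonhole the masses of cells and intervals for finitely many rational $b$ and $a$. A diagonal argument, with $\eps\to0$, gives \eqref{masses} for all rational parameters, both for boxes and for cells. We may take $X_\delta$ compact.

Draw $(\theta,\zeta)$ from the normalized restriction of $\nu\times\PP$ to $X_\delta$. This law has relative entropy $o(\log\frac1\delta)$ with respect to $\nu\times\PP$. Hence the entropy of the cell of $\zeta$, given $\theta$, is $(G(b)+o(1))\log\frac1\delta$, and that of $I_a(\theta)$ is $(h(a)+o(1))\log\frac1\delta$. Shannon's inequalities give (P1) and (P2), and \eqref{masses} extends to real parameters by monotonicity. The last assertion follows from the Frostman conditions.

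For (P3), suppose the two oscillations add up to less than $\eps r$. Let $b$ be the lowest corner of $S$, and let $\rho=\delta^r$. For each interval $J=I_a(\theta)$, tile $\RR^n$ by translates $Q$ of $B_{\theta_J}(b)$. At most $\delta^{-h(a)-G(b)-o(1)}$ of the products $J\times Q$ meet $X_\delta$. So for one of them, $X=X_\delta\cap(J\times Q)$ has measure at least $\delta^{h(a)+G(b)+o(1)}$. Center $Q$ at the origin, and use the coordinates
\[
x=\delta^{-a}\int_{\theta_J}^\theta\omega_{i-1},\qquad p=\delta^{-b_{i-1}}\gamma_{i-1}(\theta_J)\cdot\zeta,\qquad p'=\delta^{-b_i}\gamma_i(\theta_J)\cdot\zeta.
\]
Restrict $\delta^{-h(a)}\nu$ and $\delta^{-G(b)}\PP$ to the two projections of $X$, and push them forward. The vectors on the main diagonal of $S$ have gaps at most $a$. So by \eqref{compare} and \eqref{masses}, these measures satisfy the hypotheses of ($\ast$) with $t'=g+g'$.

Since $\Delta_{i+1}b<a-r$ (when this gap exists), \eqref{frame} gives $\delta^{-b_{i-1}}\gamma_{i-1}(\theta)\cdot\zeta=p+xp'+O(\rho)$ on $J\times Q$. For $(\theta,\zeta)\in X$, the box $\zeta+B_\theta(b+r\e_{i-1})$ lies in a fixed dilate of $Q$ and holds a fraction at least $\rho^{g+\eps}$ of its mass. So every covering number in ($\ast$) is $O(\rho^{-g-\eps})$. For a forbidden triple we have $g<\min\{t',(t'+\sigma)/2,1\}$, and this is a contradiction when $\eps$ is small.
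\end{proof}

\subsection{Zero length and walls}
The next argument combines Falconer's $L^2$ estimate \cite{Fa} with a splitting into heavy and light parts, in the spirit of \cite{GIOW,Ha}.

\begin{lem}\label{wallLem}
If $s=1$, the sets $X_\delta$ can be chosen so that $b_0=1$ is a wall.
\end{lem}

\begin{proof}
Let $\psi_\delta$ be the Littlewood--Paley kernel on $\RR$ at frequency $\delta^{-1}$. For $\nu$-a.e.~$\theta$ the measure $\pi_\theta\PP$ is singular, so its Littlewood--Paley series does not converge absolutely in $L^1$. Hence for arbitrarily small dyadic $\delta$,
\begin{equation}\label{bias}
\int\|\psi_\delta*\pi_\theta\PP\|_1\,d\nu(\theta)\ge|\log\delta|^{-2}.
\end{equation}

Fix $\eps>0$ and a finite family of dyadic intervals $K=[a,a+r]\subset[0,1]$, ordered by non-increasing length. Put $b^K=(1-ia)_i$ and $c^K=b^K-r(\e_0+\e_1)$. With $J=I_a(\theta)$, define
\[
M_K(\theta,\zeta)=\int\exp\big(-\|\zeta-\zeta'\|_{\theta_J,\,b^K-\eps\one}\big)\,d\PP(\zeta'),
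\]
and define $M'_K$ in the same way from $c^K$. Let $R_K(\theta)$ be $\max\{\delta,\nu(I_{a+r}(\theta))/\nu(J)\}$, rounded up to a power of $2$. Set
\[
\chi_K=\min\big\{1,\ \delta^{-2r-(n+2)\eps}R_KM_K/M'_K\big\}.
\]
This is $O(1)$-Lipschitz in $\zeta$ for the norm $\|\cdot\|_{\theta,b^K-\eps\one}$. Write $1=\prod_K\chi_K+\sum_K(1-\chi_K)\prod_{K'<K}\chi_{K'}$, and split $\PP$ accordingly. We claim that each term of the sum contributes at most $\delta^{\eps-o(1)}$ to \eqref{bias}.

Fix $K$ and $J$. Divide $J$ into $|\log\delta|^{O(1)}$ sets $J'$ on which every $R_{K'}$ is constant. On $J'$, the product of $1-\chi_K$ and the factors whose interval $K'$ starts at or before $a$ is a function $f(\zeta)$ independent of $\theta$. Every other $K'<K$ starts at or after $a+r$. Call the product of those factors $f_\theta$.

Tile $\RR^n$ by translates $Q$ of $B_{\theta_J}(c^K)$. For the intervals $K'$ occurring in $f_\theta$ we have $c^K_i\ge b_i^{K'}$ for $i\ge1$. So for $\zeta,\zeta'\in Q$,
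\[
|f_\theta(\zeta)-f_\theta(\zeta')|\lesssim\delta^\eps\big(1+\delta^{-1}|\pi_\theta(\zeta-\zeta')|\big).
\]
When evaluating the convolution at $y\in\RR$, freeze $f_\theta$ at a point of $Q$ whose projection is nearest to $y$. This gives
\[
\|\psi_\delta*\pi_\theta(ff_\theta\PP|_Q)\|_1\le\|\psi_\delta*\pi_\theta(f\PP|_Q)\|_1+O(\delta^\eps)\PP(Q).
\]

Rescale $Q$ to a unit cube, let $m$ be the image of $f\PP|_Q$, and let $\rho=\delta^r$. The kernel becomes $\psi_\rho$. By \eqref{frame}, $\pi_\theta$ becomes the inner product $\tilde\pi_\theta$ with a vector $(1,x(\theta),O(\rho),\dots,O(\rho))$, where $x'(\theta)\sim\delta^{-a}$. The multiples of these vectors by $|\xi|\sim\rho^{-1}$ lie in a box of size about $\rho^{-1}\times\rho^{-1}\times1\times\dots\times1$, and those in any unit ball have $d\xi\,d\nu|_{J'}$ measure $O(R_K\nu(J))$. As $m$ is supported in a unit cube, Plancherel's theorem gives
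\[
\int_{J'}\|\psi_\rho*\tilde\pi_\theta m\|_2^2\,d\nu\lesssim R_K\nu(J)\rho^{-2}\sum_Pm(P)^2\lesssim\nu(J)\,\delta^{(n+2)\eps}\,\PP(Q)\,M'_K(\theta_J,\zeta_Q).
\]
Here $P$ runs over a tiling by $\rho\times\rho\times1\times\dots\times1$ boxes, and $\zeta_Q$ is the center of $Q$. The second step uses that $m(P)\lesssim M_K$ on $P$, and that $\chi_K<1$ where $f\ne0$. Up to rapidly decaying tails, the $L^1$ norm is controlled by the $L^2$ norm. Since $\sum_QM'_K(\theta_J,\zeta_Q)\lesssim\delta^{-n\eps}$, the claim follows from Cauchy--Schwarz.

Thus the set $X_\delta$ where every $\chi_K\ge\delta^\eps$ has measure $\gtrsim|\log\delta|^{-2}$. Let $\eps\to0$ and let the family exhaust the dyadic intervals, both slowly, and apply Lemma \ref{limit}. We obtain
\begin{equation}\label{window}
G(b^K)-G(c^K)+h(a+r)-h(a)\le2r\qquad\text{for every dyadic }K=[a,a+r]\subset[0,1].
\end{equation}
By (P2), this persists if the coordinates $i\ge2$ of both vectors are increased to common values.

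Fix $b_2,\dots,b_{n-1}$. Take $0<a<1$ such that the other gaps of $(1,1-a,b_2,\dots)$ are less than $a$, and such that $\sigma=h'(a)$ and $g'=\partial_1G(1,1-a,b_2,\dots)$ exist. Suppose $g'>1-\sigma$. Rescale the first two variables of $G$ along the dyadic intervals containing $a$. A subsequential limit $G_\infty$ on $[-1,0]^2$ has $\partial_1G_\infty\ge g'$ by (P2), and therefore $\partial_0G_\infty=1$ a.e.~by (P3). Now \eqref{window} gives $1+g'+\sigma\le2$, a contradiction. So $g'\le1-\sigma$, and integration gives \eqref{wall}. (For $a>1$ we have $g'=0$.)
\end{proof}

\subsection{Applying Theorem \ref{MP}}
The base of $\e_0$ at time $0$ is $\{\tau\one\colon0\le\tau\le1\}$. If $s=1$, then Lemma \ref{wallLem} and Theorem \ref{MP}(ii) give $0\ge G(\e_0)-1\ge t_0-\sum\lambda_i$, which is false.

Let $s<1$. For $\nu$-a.e.~$\theta$, the measure $\pi_\theta\PP$ lives on an $\mathcal H^s$-null set, so its upper $s$-density is infinite almost everywhere. By Borel--Cantelli, for arbitrarily small dyadic $\delta$ the set $X_\delta=\{(\theta,\zeta)\colon\pi_\theta\PP(B(\pi_\theta\zeta,\delta))\ge\delta^s\}$ has measure at least $|\log\delta|^{-2}$. Lemma \ref{limit} gives a profile with $G(\e_0)\le s$. The admissible vectors form a convex set, which contains $\one$ by Lemma \ref{family}. Moving $\lambda$ slightly towards $\one$, we arrange that $\lambda_0>s$ and $\sum\lambda_i<t_0$. Theorem \ref{MP}(i) now gives $G(\e_0)\ge\lambda_0>s$, a contradiction. This proves Proposition \ref{crit}.

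\section{The geometry of profiles}
\subsection{Symmetries and blow-ups}
The class of profiles with a given $\eps_*$ is preserved by each of the following operations:
\begin{itemize}
\item restriction, addition of constants, and locally uniform limits;
\item translation of $b$ by $(\tau-ia)_i$, together with translation of time by $a$;
\item dilation of all variables and values by a common factor;
\item \emph{freezing} the coordinates outside a block $N'$ of consecutive indices, provided that the gaps which involve a frozen coordinate are at most $\inf\mathcal T$.
\end{itemize}
In particular, we may \emph{blow up} at a vector whose gaps equal $a$ within $N'$ and are less than $a$ elsewhere, and obtain a profile indexed by $N'$. If $h$ is differentiable at $a$, then the new $h$ is linear. Walls are preserved in the same way.

There is also a \emph{duality}. Put $b_i^*=-b_{n-1-i}$, $G^*(b^*)=G(b)-\sum b_i$ and $\lambda_i^*=\mu_{n-1-i}$. This preserves profiles (with $\eps_*$ relabelled), admissibility and $E$. It exchanges the two ends of each base.

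\subsection{Bases}
Let $b$ be unimodal above $a<\Delta(b)$, and write $\{i\colon\Delta_ib>a\}=\{j+1,\dots,k\}$. The sequence $b_i+ia$ decreases strictly on $[j,k]$ and is non-decreasing on either side. So $\B(b,a)$ consists of the points
\begin{equation}\label{baseFormula}
z_i(\tau)=\begin{cases}\min(b_i,\tau-ia),&i\le j,\\ \tau-ia,&j\le i\le k,\\ \max(b_i,\tau-ia),&i\ge k,\end{cases}\qquad b_k+ka\le\tau\le b_j+ja.
\end{equation}
If $a\ge\Delta(b)$, the base is $\{b\}$. By its definition, the base is Lipschitz in $(b,a)$.

We say that $b$ \emph{lies over} an $a$-path $z(\tau)$ if $b_i=z_i(\tau_i)$ for some non-increasing sequence $\tau_i$. The vectors over a given path are closed under $\vee$ and $\wedge$.

\begin{lem}\label{bases}
Let $b$ be unimodal above $a$.
\begin{enumerate}
\item[(a)] If $b$ lies over an $a$-path, then $\B(b,a)$ is part of that path.
\item[(b)] If $z\in\B(b,a)$, then $b\vee z$ and $b\wedge z$ are unimodal above $a$. Their bases are the two arcs into which $z$ divides $\B(b,a)$.
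\item[(c)] If $a<a'\le\Delta(b)$ and $y\in\B(b,a')$, then $y$ is unimodal above $a$, $\Delta(y)=a'$, and $\B(y,a)\subset\B(b,a)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), add $ia$ to the $i$-th coordinate of every vector, so that the ends $z^\pm$ of the path become non-decreasing. Suppose $\Delta(b)>a$, and let $b_k\le\tau\le b_j$. Then $z_i^-\le\tau$ for $i\le k$, and $\tau\le z_i^+$ for $i\ge j$. Since $b_j>z_j^-$ we have $\tau_j\ge b_j\ge\tau$, and similarly $\tau_k\le\tau$. Hence \eqref{baseFormula} agrees with the path. Suppose instead $\Delta(b)\le a$. Then the intervals $\{\tau\colon z_i(\tau)=b_i\}$ meet pairwise, so they have a common point.

Part (b) is read off from \eqref{baseFormula}. For (c), use \eqref{baseFormula} at time $a'$. The vector $y$ has a block of gaps equal to $a'$. On each side there is one gap lying between $a'$ and the corresponding gap of $b$, and the remaining gaps are those of $b$. So $y$ is unimodal above $a$. Moreover, $b$ lies over $\B(b,a)$. So does $y$: its parameters come from those of $b$ by taking the minima and maxima in \eqref{baseFormula} with the decreasing sequence $\tau-i(a'-a)$. Now apply (a).
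\end{proof}

\subsection{Linear blow-ups}
Let $\Pi=\{(\tau-ia)_{i\in N}\colon\tau,a\in\RR\}$.

\begin{lem}\label{linear}
Let $(G,h)$ be a profile on $\RR^N$, with $\mathcal T=\RR$ and $h'\equiv\sigma>0$. Then some limit of translates along $\Pi$ and dilates of $G$ is a linear function $g\cdot b$, and
\begin{equation}\label{rule}
g_i>0\quad\Longrightarrow\quad g_{i-1}\ge\min(1,g_i+\sigma).
\end{equation}
\end{lem}

\begin{proof}
Let $j=\min N$. For each $R$, the difference $G(R,b')-G(-R,b')$ is bounded and non-increasing in the other variables $b'$. The vector $(i-j)_i\in\Pi$ has first coordinate $0$, and its other coordinates are positive. Translate by large multiples of it. In a subsequential limit all these differences are constant, so by (P2) the limit has the form $G_j(b_j)+G'(b')$. Repeating this with $j+1,j+2,\dots$, we reach a function $\sum_iG_i(b_i)$. It is differentiable at almost every point of $\Pi$, and we blow up at such a point. Finally, \eqref{rule} is (P3) for a linear function.
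\end{proof}

\section{Profiles with linear $h$}
\subsection{The minimum principle}
We allow extra bounds on the first and last partial derivatives. These will be needed in Lemma \ref{apex}.

\begin{prop}\label{const}
Let $(G,h)$ be a profile with $h'\equiv\sigma>0$ and $0\le\underline g_i\le\partial_iG\le\overline g_i\le1$. Assume that $\underline g_i=0$ except possibly at the first index, and $\overline g_i=1$ except possibly at the last. Let $\beta$ have gaps in $[0,\sigma]$, and let $\lambda_i$ be the point of $[\underline g_i,\overline g_i]$ nearest to $\beta_i$. Then $E(b)\ge\min_{\B(b,a_0)}E$ for each $b$ unimodal above $a_0$, provided the base lies in the domain and $[a_0,\Delta(b)]\subset\mathcal T$.
\end{prop}

\begin{proof}
We treat all the vectors $\beta+\omega\one$, $\omega\in\RR$, together. We induct on the size of the block $N=[j,k]$, the case $j=k$ being trivial.

A \emph{triangle} is a profile with the given $\sigma$, $\eps_*$ and derivative bounds, with $\mathcal T=[-1,0]$ and $G(0)=0$, defined on the smallest box that contains the segment
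\[
x(p)=(i-p)_{i\in N},\qquad j\le p\le k.
\]
This segment is $\B(0,-1)$. The \emph{rate} of the triangle is $\min_pE(x(p))$. By compactness there is a largest rate $\kappa(\omega)$, and it is continuous in $\omega$.

Put $m_b(a)=\min_{\B(b,a)}E$. Rescaling at a minimizer and using Lemma \ref{bases}(c), we get
\begin{equation}\label{dini}
m_b(a-r)\le m_b(a)+\kappa(\omega)_+\,r\qquad\text{for small }r>0.
\end{equation}
By induction, the last term can be omitted if some minimizer has a gap less than $a$. Since $m_b$ is Lipschitz, it suffices to show that $\kappa\le0$.

Suppose not. For large $|\omega|$ we have $\lambda=\underline g$ or $\lambda=\overline g$, and then $\kappa(\omega)\le0$. Maximize $\kappa(\omega)+\eps|\omega+\beta_{j+1}|$ over a large interval. If $\eps$ is small, the maximizer $\omega$ is interior and $\kappa=\kappa(\omega)>0$. Fix this $\omega$, and call a triangle of rate $\kappa$ \emph{extremal}.

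\emph{Step 1. In an extremal triangle, the set of minimizing $p$ is not a single endpoint.} Suppose it is $\{j\}$, and decrease $\omega$. To first order, the rate changes as $E(x(j))$ does, so it does not decrease. If $0<\beta_i+\omega\le\overline g_i$ for some $i>j$, the rate grows at speed at least $1$. If $\beta_{j+1}+\omega\le0$, the added term grows at speed $\eps$. Both cases contradict the choice of $\omega$. In the remaining case, induction on $i$ gives $\lambda_i=\overline g_i$ for all $i>j$. Then $E(x(j))\le0$, which is false. The endpoint $k$ is handled in the same way by increasing $\omega$; note that $\beta_{k-1}+\omega\ge1$ implies $\beta_{j+1}+\omega\ge0$.

\emph{Step 2. Cutting.} Let $z=x(p)$ be an interior minimizer in an extremal triangle. The two arcs on either side of $z$ are the bases of smaller triangles, of durations $r_1$ and $r_2$ with $r_1+r_2=1$. After time $-1+r_1$, each point on a base of $0\vee z$ has a gap smaller than the time. So \eqref{dini} gives $E(0\vee z)\ge\kappa-\kappa r_1$, and likewise $E(0\wedge z)\ge\kappa-\kappa r_2$. By (P2) these two values add up to at most $\kappa$. Hence $m_{0\vee z}$ decreases at speed exactly $\kappa$ until time $-1+r_1$, and at that time its minimizer must be the apex of the smaller triangle. Thus both smaller triangles are extremal after rescaling.

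\emph{Step 3.} Suppose that in some extremal triangle, not every $p$ is a minimizer. By Step 2, there is an extremal triangle with no interior minimizer. A minimizer on $\B(0,-\frac12)$ is then the apex of an extremal triangle of half the size. The base of this triangle contains just one minimizer, which is an endpoint. This contradicts Step 1.

So every $p$ is a minimizer, and Step 2 gives $E(rx(p))=\kappa r$ for all $p$ and $0\le r\le1$. Blow up at an interior point and apply Lemma \ref{linear}. We obtain $g$ with $\sum(g_i-\lambda_i)=0$ and $\sum i(g_i-\lambda_i)=\kappa>0$. Hence there are $i<l$ with $g_i<\lambda_i$ and $g_l>\lambda_l$. The second inequality gives $g_l>\max(0,\beta_l+\omega)$, and so $g_i\ge\min(1,\beta_i+\omega)$ by \eqref{rule}. Together with $g_i\ge\underline g_i$, this gives $g_i\ge\lambda_i$, a contradiction.
\end{proof}

\subsection{Two consequences}

\begin{lem}\label{start}
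Theorem \ref{MP}(i) holds for $\lambda=\frac12\one$.
\end{lem}

\begin{proof}
By \eqref{frost}, there are times $a>a_0$ arbitrarily near $a_0$ with $h'(a)>0$. By continuity it suffices to work with the base $z(\tau)$, $\tau^-\le\tau\le\tau^+$, at such a time. Put $\phi(\tau)=E(z(\tau))$.

For almost every $\tau$, the indices with $z_i'(\tau)=1$ form a block $N_1$, and those which also have $b_i>z_i(\tau)$ form an initial segment $N_2$ of it. By \eqref{baseFormula}, $f(\tau)=\#N_2/\#N_1$ is non-increasing. Blow up at $z(\tau)$ in the block $N_1$, keeping only later times. Apply Proposition \ref{const} with the constant vector whose sum is the slope of $G$ along the base. This gives $E(z(\tau)+r\one_{N_2})-E(z(\tau))\ge f(\tau)\phi'(\tau)r-o(r)$. By (P2), $\frac d{d\tau}E(b\wedge z(\tau))\ge f\phi'$ almost everywhere. Therefore $E(b)\ge\phi(\tau^-)+\int f\phi'$, and the right side is an average of values of $\phi$.
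\end{proof}

\begin{lem}\label{flux}
Let $(G,h)$ be a profile on $\{b\in\RR^N\colon b_0\le0\}$, with $\mathcal T=\RR$, $h'\equiv\sigma>0$, and a wall at $0$. If $G((-ia)_i)=-La$ for all $a$, then $L\le\sum_{i\in N}i(1-i\sigma)_+$.
\end{lem}

\begin{proof}
Otherwise $L>\sum i\lambda_i$, where $\lambda_i=(1-i\sigma')_+$ for some $0<\sigma'<\sigma$. Then $E((-i)_i)<0$. By Proposition \ref{const}, the minimum of $E$ on $\B((-i)_i,0)$ is negative, so it is attained at some $-x\one$ with $x>0$. Since $\lambda_0=1$, the vector $b=(0,-x,\dots,-x)$ has $E(b)\le E(-x\one)$. By \eqref{wall}, $E(b+\frac x2\e_1)<E(b)$. This contradicts Proposition \ref{const} for $b+\frac x2\e_1$.
\end{proof}

\section{Proof of Theorem \ref{MP}}
\subsection{Reduction to a case of equality}\label{ties}
Call $\lambda$ \emph{strict} if it lies in $(0,1)^n$, has gaps in $[0,\alpha)$, and satisfies \eqref{A1} and \eqref{A2} strictly with $u,v>0$. The vector $\frac12\one$ is strict: take $u=v$, and use the convexity of $S_0$. The conditions are jointly convex in $(\lambda,u,v)$. So on the segment from $\frac12\one$ to an admissible vector, every point except perhaps the last is strict.

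The points of this segment for which (i) holds, for all profiles with a given $\eps_*$, form a closed set. It contains $\frac12\one$ by Lemma \ref{start}. Suppose that it is not the whole segment. Then there is a strict $\lambda$ for which (i) holds, but which is a limit of vectors for which it fails. Restrict each counterexample to the box between its two ends, freeze the coordinates in which the ends agree, and rescale so that $\Delta(b)-a_0=1$. A subsequential limit is a \emph{tie} for $\lambda$: a pair $(b,a_0)$ as in Theorem \ref{MP}, with
\[
\Delta(b)>a_0,\qquad E(b)=\min_{\B(b,a_0)}E=0.
\]
We will show that no tie exists. In doing so we may use (i) for this $\lambda$. Put
\[
d(a)=\frac{h(a)-h(a_0)-\alpha(a-a_0)}{\alpha(1-\alpha)}\ge0.
\]
By (i) and Lemma \ref{bases}, $E\ge0$ at each vector that lies over the base and is unimodal above $a_0$. In particular $E\geq0$ on all later bases of $b$. We make three observations.

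\begin{enumerate}
\item[(T1)] If $E(z)=0$ at a point $z$ of the base, then $E(b\vee z)=E(b\wedge z)=0$ by (P2).
\item[(T2)] If $d(a')=0$ with $a_0<a'<\Delta(b)$, then by (i) some $y\in\B(b,a')$ has $E(y)=0$. Both $(b,a')$ and $(y,a_0)$ are ties.
\item[(T3)] The function $h$ does not have a left derivative $\sigma\ge\alpha$ at $\Delta(b)$. Otherwise, blow up at $b$ in the block of its largest gaps, and let $\bar\imath$ be the mean index of this block. Proposition \ref{const} with $\beta_i=\lambda_i-\eps(i-\bar\imath)$ gives a point on an earlier base where $E<0$.
\end{enumerate}

If $d$ vanished identically, or $E$ vanished on the whole base, then (T2) or (T1) would give ties whose largest gap takes every value in $(a_0,\Delta(b))$. This contradicts (T3) and \eqref{frost}. So by (T2) and then (T1), we may assume that
\begin{equation}\label{hump}
d>0\text{ on }(a_0,\Delta(b)),\qquad E>0\text{ on }\B(b,a_0)\setminus\{b^-,b^+\}.
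\end{equation}

Let $j<k$ be as in \eqref{baseFormula} at time $a_0$. Call an end \emph{free} if $E>0$ there. We may also assume that if $b^-$ is not free, then
\begin{equation}\label{ends}
E(b+x\e_k)>0\text{ for small }x>0,\qquad E(b\vee z)>0\text{ for }z\in\B(b,a_0)\setminus\{b^-\}\text{ near }b^-,
\end{equation}
and that the dual statement holds at $b^+$. Indeed, if \eqref{ends} fails, replace $b$ by one of these vectors, very close to $b$, at which $E=0$. The new tie satisfies \eqref{hump}, and either its lower end is free or $k$ has increased by one. Such replacements can occur only finitely often.

\subsection{The two rates}\label{rates}
Let $j^*\le j$ be minimal and $k^*\ge k$ maximal such that the gaps of $b$ within $[j^*,j]$ and within $[k,k^*]$ all equal $a_0$. Take $u,v$ from Definition \ref{adm}, and put $p_*=j+v/(1-\alpha)$. Define
\[
w_i=\big(u+(k-i)\alpha\big)_+,\qquad w_i'=\big(v+(i-j)\alpha\big)_+,\qquad C_-=\sum_{i=j^*}^{k^*}\mu_iw_i,\qquad C_+=\sum_{i=j^*}^{k^*}\lambda_iw'_i,
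\]
\[
M=(1-\alpha)\sum_{j<i<k}\big(\mu_i(i-p_*)_++\lambda_i(p_*-i)_+\big),\qquad C_0=\sum_{i=k}^{k^*}\mu_iw_i+\sum_{i=j^*}^{j}\lambda_iw_i'+M.
\]
In $C_--C_0$, the terms with $i\ge k$ cancel. The term with $j\le i<k$ equals $(k-i)\mu_i-(v-(i-j)(1-\alpha))_+$. The term with $i<j$ is at least $(k-j)\mu_i-(v-(j-i)\alpha)_+$. So the strict form of \eqref{A2}, and dually of \eqref{A1}, gives
\begin{equation}\label{gain}
C_0<\min(C_-,C_+).
\end{equation}

Fix $\rho>0$ much smaller than every non-zero difference of the numbers $b_i+ia_0$, and than the range of \eqref{ends}. Let $a_1$ be the midpoint of $[a_0,\Delta(b)]$. For small $\eta>0$, let $[\ua(\eta),\oa(\eta)]$ be the closure of the component of $\{a\in[a_0,\Delta(b)]\colon d(a)>\eta\}$ that contains $a_1$. Then $d(\ua(\eta))=\eta$, so \eqref{frost} holds on this interval with $\ua(\eta)$ in place of $a_0$. As $\eta\to0$, the interval increases to $[a_0,\Delta(b)]$.

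\subsection{Moving an end of the base}
For $a\ge a_0$ near $a_0$ and $0\le q\le8\rho$, define $z(a,q)$ by
\[
z_i(a,q)=\begin{cases}\min\big(b_i,\,b_k+q+(k-i)a\big),&i<k,\\ \max\big(b_i,\,b_k+q+(k-i)a\big),&i\ge k.\end{cases}
\]
Let $Y(a,q)$ be the set of $y$ with $\Delta(y)\le a$ such that $y_i=z_i(a,q)$ for $i\le k$, and $z_i(a,q)\le y_i\le z_i(a_0,q)$ for $i>k$. This polytope is Lipschitz in $(a,q)$. If $y\in Y(a,q)$, $a'\ge a$ and $q'\ge q$, then $y\vee z(a',q')\in Y(a',q')$.

For $0\le x\le2\rho$, put
\[
c^x=b-10\rho\one_{[j^*,k-1]}+x\e_k,\qquad\Xi_x(y)=E(c^x\vee y)-E(c^x).
\]
By (P2), $\Xi_x(y)$ bounds the cost of replacing $b'$ by $b'\vee y$, for any $b'\ge c^x$ that agrees with $c^x$ in the coordinates $i\ge k$. Put $(k',\bar q)=(k,4\rho)$ if $x=0$, and $(k',\bar q)=(k+1,x)$ if $x>0$.

\begin{lem}\label{corner}
Given $x$ and $\xi>0$, let $q(\eta)$ be the largest $q\in[0,8\rho]$ with $\min_{Y(\ua(\eta),q)}\Xi_x\le\xi\eta$. The following holds for almost every $\xi>\sum_{i=k'}^{k^*}\mu_iw_i$, and all $\eta$ below a threshold independent of $x$ and $\xi$. If $q(\eta)<\bar q$, then
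\[
E\ge\Big(\xi+\sum_{i=j^*}^{k'-1}\mu_iw_i\Big)\eta\quad\text{on }Y(\ua(\eta),q),\qquad q(\eta)\le q\le\bar q.
\]
The inequality is strict if $\mu_{k'-1}>0$.
\end{lem}

The proof uses only that (i) holds for $\lambda$, that $\lambda\in[0,1]^n$ has gaps in $[0,\alpha]$, that $E\ge0$ on $\B(b,a_0)$, and that $d>0$ on $(a_0,\Delta(b))$.

\begin{proof}
Write $c=c^x$, $\Xi=\Xi_x$, $\Xi^\sharp(a,q)=\min_{Y(a,q)}\Xi$ and $\Gamma(a,q)=E(c\wedge z(a,q))$. By (P2), $E\ge\Xi^\sharp(a,q)+\Gamma(a,q)$ on $Y(a,q)$, so we need a lower bound for $\Gamma$. The function $\Xi^\sharp$ is Lipschitz and non-increasing in $a$. Hence $q(\eta)$ is non-decreasing.

\emph{Step 1. Monotonicity.} Let $a=\ua(\eta)$ and $q=q(\eta)<\bar q$. Let $y\in Y(a,q)$ minimize $\Xi$, and let $P$ be the $a$-path $\{y\vee z(a,q')\colon q\le q'\le8\rho\}$. We claim that $y$ minimizes $E$ on $P$. If $y'\in P$ and $y'\ne y$, then $\Xi(y')>\Xi(y)$. By (P2), the vector $y'\wedge(c\vee y)$ has smaller $E$ than $y'$. It lies over $P$, and at most two consecutive gaps of it exceed $a$. So by (i), $y'$ is not a minimizer. This proves the claim.

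Now let $q\le q'\le\bar q$, and let $a'\ge a$ be near $a_0$. The vector $y^*=(c\wedge z(a',q'))\vee y$ is unimodal above $a$ and lies over $P$. By (P2) and (i),
\[
\Gamma(a',q')-\Gamma(a,q)\ge E(y^*)-E(y)\ge0.
\]
In particular, $\Lambda(\eta)=\Gamma(\ua(\eta),q(\eta))$ is non-decreasing. Also $\Lambda(0^+)\ge0$, by (i) at time $a_0$. So it is enough to prove that $\Lambda'\ge\sum_{i=j^*}^{k'-1}\mu_iw_i$ almost everywhere, strictly if $\mu_{k'-1}>0$.

\emph{Step 2. Linearization.} The points $(a,q)$ at which one of $h$, $z$, $\Xi^\sharp$, $\Gamma$ is not differentiable form a null set. Its image under the Lipschitz map $(d,\Xi^\sharp)$ is also null. So for almost every $\xi$, the point $(\ua(\eta),q(\eta))$ avoids this set for almost every $\eta$. Fix such an $\eta$ at which the monotone functions $\ua$ and $q$ have derivatives $\dot a$ and $\dot q$. With $\sigma=h'(\ua(\eta))$ we have
\[
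(\sigma-\alpha)\dot a=\alpha(1-\alpha),\qquad\text{so}\quad\sigma>\alpha\quad\text{and}\quad\dot a\ge\alpha.
\]
The coordinates of $z(a,q)$ that move form a block, which contains $[j^*,k]$ and ends at or before $k^*$. Their speeds are $\dot z_i=\dot q+(k-i)\dot a$.

Take nearby points $z=z(a,q)$ and $z'=z(a+r\dot a,q+r\dot q)$ with $r>0$, and let $y$ minimize $\Xi$ on $Y(a,q)$. By (P2), the increments of $\Gamma$ and $\Xi^\sharp$ between these points are respectively
\[
\ge E\big((c\wedge z')\vee z\big)-E(z)\qquad\text{and}\qquad\le E(z\vee z')-E\big((z\vee z')\wedge(c\vee y)\big).
\]
In the first expression, exactly the coordinates $i<k'$ move from $z$ to $z'$. The two vectors in the second expression lie between $z$ and $z\vee z'$, and differ only in coordinates $i\ge k'$. These inequalities pass to the blow-up at all points of $\Pi$, and hence to the linear function of Lemma \ref{linear}. With $f_i=g_i-\lambda_i$, they become
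\begin{equation}\label{twoSums}
\Lambda'(\eta)\ge\sum_{i<k'}f_i\dot z_i,\qquad\xi\le\sum_{i\ge k'}(f_i)_+(\dot z_i)_+.
\end{equation}

\emph{Step 3. Propagation.} Call an index $i$ \emph{large} if $f_i>0$ and $f_i\dot z_i>\mu_iw_i$. By \eqref{twoSums}, some $i\ge k'$ is large. Suppose that $i$ is large and $\mu_{i-1}>0$. We show that $i-1$ is large. Note that $\dot z_i>w_i$, because $f_i\le\mu_i$.

If $g_{i-1}=1$, then $f_{i-1}\dot z_{i-1}=\mu_{i-1}(\dot z_i+\dot a)>\mu_{i-1}(w_i+\alpha)$. Otherwise \eqref{rule} gives $f_{i-1}\ge f_i+\sigma-\Delta_i\lambda$. Since $\Delta_i\lambda\le\alpha<\sigma\le1$, we have $(\sigma-\Delta_i\lambda)\dot a\ge\alpha(1-\Delta_i\lambda)\ge\alpha\mu_{i-1}$. Therefore
\[
f_{i-1}\dot z_{i-1}\ge f_i\dot z_i+(\sigma-\Delta_i\lambda)\dot a>\mu_{i-1}(w_i+\alpha).
\]
As $w_i+\alpha\ge w_{i-1}$, the index $i-1$ is large in both cases. If we reach an index with $\mu_{i-1}=0$, then \eqref{rule} gives $f_l=0$ for all $l<i$. The first inequality in \eqref{twoSums} now completes the proof.
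\end{proof}

\subsection{Moving the vector $b$}
Put $F(x)=E(c^x)-E(c^0)$ if $b^-$ is not free, and $F(x)=\mu_kx$ if it is. By \eqref{ends} and (P2), $F>0$ on $(0,2\rho]$. Consider vectors within $2\rho$ of $b$ in each coordinate, and equal to $b$ outside $[j,k]$. For these, raising the $k$-th coordinate from $b_k+x$ to $b_k+x'$ increases $E$ by at most $F(x')-F(x)$. Let $F^*$ be the dual function, which controls lowering the $j$-th coordinate.

\begin{lem}\label{apex}
Let $\eps>0$. For all small $\eta$ there is a vector $b'$, unimodal above $a_0$ and equal to $b$ outside $[j,k]$, with $|b'-b|_\infty\le2\rho$, $b'_k>b_k$, $b'_j<b_j$, $\Delta(b')\le\oa(\eta)$, and
\[
F(b_k'-b_k)\ge\mu_ku\eta,\qquad F^*(b_j-b_j')\ge\lambda_jv\eta,\qquad E(b')\le(\mu_ku+\lambda_jv+M+\eps)\eta.
\]
\end{lem}

\begin{proof}
For small $\xi\ge0$, let $X(\xi)$ be the largest $x\in[0,2\rho]$ with $F(x)\le\xi$. Define $X^*$ from $F^*$ in the same way. For $a\le\Delta(b)$ near $\Delta(b)$, let $T(\xi,\xi^*,a)$ be the minimum of $E(y)$ over the vectors $y$ that are unimodal above $a_0$, equal $b$ outside $[j,k]$, and satisfy
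\[
\Delta(y)\le a,\qquad y_k\ge b_k+X(\xi),\qquad y_j\le b_j-X^*(\xi^*),\qquad|y-b|_\infty\le\rho+n(\Delta(b)-a).
\]
Then $T(0,0,\Delta(b))\le0$, and $T$ is non-decreasing and $1$-Lipschitz in $\xi$ and $\xi^*$. If $y$ is allowed at time $a$ and $a'<a$, then every point of $\B(y,a')$ is allowed at time $a'$. Hence $T+Ca$ is non-decreasing in $a$ for some $C$. Also, by (i),
\begin{equation}\label{excursion}
T(\xi,\xi^*,a')\le T(\xi,\xi^*,a)\qquad\text{if }d\ge d(a')\text{ on }[a',a].
\end{equation}

A function that is monotone in each variable is differentiable almost everywhere \cite{CC}. So at almost every point $T$, $h$, $X$ and $X^*$ are differentiable, as are $F$ at $X(\xi)$ and $F^*$ at $X^*(\xi^*)$. At such a point, write $\partial_\xi T=1-\vartheta_k$, $\partial_{\xi^*}T=1-\vartheta_j$ and $\sigma=h'(a)$. We claim that if $\sigma\le\alpha$, then
\begin{equation}\label{HJ}
-\partial_aT\le\frac{\alpha-\sigma}{\alpha(1-\alpha)}\big(\vartheta_k\mu_ku+\vartheta_j\lambda_jv+M\big).
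\end{equation}

Let $y$ be a minimizer. If $\Delta(y)<a$, then $\partial_aT\ge0$ and we are done. Otherwise, blow up at $y$ in the block $N\subset[j,k]$ of its largest gaps. If $y_k=b_k+X(\xi)$, put $\phi_k=F'(X(\xi))\in(0,\mu_k]$. If not, then $\vartheta_k=1$, and we put $\phi_k=\mu_k$. Define $\phi_j\in[-\lambda_j,0)$ dually. For $j<i<k$ put $\vartheta_i=1$ and $\phi_i=0$. In the blow-up, $\partial_kE\le\phi_k$ and $\partial_jE\ge\phi_j$, whenever these indices lie in $N$.

Let $x(p)=(i-p)_{i\in N}$, with $\min N\le p\le\max N$. The vector $y+rx(p)$ is allowed at time $a-r$. It remains allowed when $\xi$ is increased by $r\phi_k(k-p)-o(r)$ if $k\in N$, and similarly for $\xi^*$. So in the blow-up,
\begin{equation}\label{test}
-\partial_aT\le E(x(p))-\sum_{i\in N}(1-\vartheta_i)\phi_i(i-p).
\end{equation}
If $\sigma=0$, take the $p$ nearest to $p_*$. Then \eqref{HJ} follows from \eqref{test}, the bounds on $\partial_jE$ and $\partial_kE$, and $-\lambda_i\le\partial_iE\le\mu_i$.

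If $\sigma>0$, put $\kappa=1-\sigma/\alpha$. Apply Proposition \ref{const} with the above derivative bounds and $\beta=(1-\kappa)\lambda+\omega\one$. It gives $p$ with $E(x(p))\le\sum f_i(i-p)$, where $f_i$ is the number nearest to $\omega-\kappa\lambda_i$ in the permitted range of $\partial_iE$. This range contains $0$. Put $f_i'=f_i-(1-\vartheta_i)\phi_i$, so that $f'_k\le\vartheta_kf_k$ and $f'_j\ge\vartheta_jf_j$. By continuity we can choose $\omega$ with $\sum_{i\in N}f_i'=0$. Then \eqref{test} gives
\[
-\partial_aT\le\sum_{i\in N}f_i'(i-p)\qquad\text{for every real }p.
\]
If $\omega<0$, then all $f_i\le0$, and $p=j$ shows that $-\partial_aT\le0$. If $\omega>\kappa$, use $p=k$ in the same way. Otherwise $-\kappa\lambda_i\le f_i\le\kappa\mu_i$ for all $i$, and $p=p_*$ gives \eqref{HJ}.

We now prove the lemma. If $d(\Delta(b))>0$, a minimizer for $T(\mu_ku\eta,\lambda_jv\eta,\Delta(b))$ will do. Otherwise put $\eta(a)=\min_{[a_1,a]}d$ and $\Phi(a)=T(\xi\eta(a),\xi^*\eta(a),a)$. By Fubini's theorem we can choose $\xi>\mu_ku$ and $\xi^*>\lambda_jv$, each within $\eps/2$, so that the above differentiability holds along this curve for almost every $a$. By \eqref{HJ},
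\[
-\Phi'\le-(\xi+\xi^*+M)\,\eta'\qquad\text{a.e.~on }\{a\colon d(a)=\eta(a)\}.
\]
On each complementary interval $\eta$ is constant, and by \eqref{excursion} $\Phi$ is no larger at the left endpoint than at the right. Since $\Phi+C'a$ is non-decreasing for some $C'$, these estimates integrate to $\Phi(a)\le(\xi+\xi^*+M)\eta(a)$. Take a minimizer at $a=\oa(\eta)$.
\end{proof}

\subsection{Proof of part (i)}
Fix a small $\eps>0$. If $b^-$ is not free, apply Lemma \ref{corner} with $x=0$ and a value $\xi_0$ within $\eps$ of its lower bound. Call the resulting function $q_0(\eta)$. By \eqref{ends} and (P2), $\Xi_0(z(a_0,q))>0$ for $0<q\le8\rho$. Hence $q_0(\eta)\to0$ as $\eta\to0$.

Fix a small $\eta$, put $a=\ua(\eta)$, and take $b'$ from Lemma \ref{apex}. If $b^-$ is free, put $y^-=z(a,0)$. Otherwise apply Lemma \ref{corner} again, with $x=b'_k-b_k$ and a value $\xi_1\in(\xi_0-\mu_ku,\ \xi_0-\mu_ku+\eps)$. This gives $q_1$, and a point $y^-\in Y(a,q_1)$ with $\Xi_x(y^-)\le\xi_1\eta$. We claim that
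\begin{equation}\label{level}
E\ge C_-\eta\quad\text{on }Y(a,q),\qquad q_1\le q\le4\rho.
\end{equation}
If $q_1\ge q_0$, this follows from the first application of Lemma \ref{corner}. If $q_0\ge x$, then $\Xi_x=\Xi_0-F(x)$ on $Y(a,q_0)$, and this forces $q_1\ge q_0$. The remaining case is $q_1<q_0<x$. There the two applications cover $[q_0,4\rho]$ and $[q_1,x]$. This proves \eqref{level}.

Define $y^+$ dually, and put $b''=(b'\vee y^-)\wedge y^+$. By (P2) and Lemma \ref{apex},
\[
E(b'')\le(C_0+5\eps)\eta.
\]
The vector $b''$ is unimodal above $a$, has $\Delta(b'')\le\oa(\eta)$, and lies over the $a$-path from $y^-$ to $y^+$. This path lies within $O(a-a_0)$ of $\B(b,a_0)$. If $b^-$ is not free, the points of the path with $k$-th coordinate at most $b_k+4\rho$ lie in the sets \eqref{level}, so $E\ge C_-\eta$ there. Dually, $E\ge C_+\eta$ on the corresponding part near $b^+$, if that end is not free. On the rest of the path, \eqref{hump} bounds $E$ below by a positive constant independent of $\eta$.

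By \eqref{gain}, when $\eps$ and $\eta$ are small, $E(b'')$ is less than the minimum of $E$ on its base. This contradicts (i) for $\lambda$. So there is no tie, and (i) holds for every admissible vector.

\subsection{Proof of part (ii)}
By continuity, convexity and Lemma \ref{family}, we may assume that $0<\mu_i<\min(1,i\alpha)$ for $i\ge1$. Part (ii) is trivial for the vector $\one$, since $E$ is then non-increasing. We argue as in Section \ref{ties}, along the segment from $\one$ to $\lambda$. So we may assume that (ii) holds for $\lambda$, which may now equal $\one$, and that $E(b)=E(b^+)=0$ with $\Delta(b)>a_0$. We must reach a contradiction.

Let $W(a)$ be the upper end of $\B(b,a)$. Raising the $0$-th coordinate to the wall does not increase $E$, since $\lambda_0=1$. So (ii) gives
\begin{equation}\label{reach}
E(y)\ge E(W(a))
\end{equation}
whenever $\Delta(y)\le a$, $y\le W(a)$, $y_i\ge b_i$ for $i\ge1$, and $d\ge d(a)$ on $[a,b_0-y_1]$. In particular $E\ge0$ on $\B(b,a_0)$, and by (i) also on all later bases.

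For small $x>0$ we have $W(\Delta(b)-x)=b+x\e_1$. So \eqref{wall} gives
\begin{equation}\label{topWall}
0\le E(b+x\e_1)\le\alpha(1-\alpha)\big(d(\Delta(b)-x)-d(\Delta(b))\big)-(\alpha-\mu_1)x.
\end{equation}
Thus $d$ has a last zero $a'$ in $[a_0,\Delta(b))$. By (ii), $E(W(a'))=0$. Replacing $a_0$ by $a'$, we may assume that $d>0$ on $(a_0,\Delta(b))$.

We use the notation of Section \ref{rates}, with $j=0$, $k=1$, $u=1-\alpha$ and $v=0$. Then $w_i=(1-i\alpha)_+$, and
\[
\sum_{i=1}^{k^*}\mu_iw_i<C_+=\sum_{i=1}^{k^*}i\alpha\lambda_i.
\]
By \eqref{reach} and (i), $E(W(\ua(\eta)))$ is non-decreasing for small $\eta$. For almost every $\eta$, Lemma \ref{flux} applies to the blow-up at $W(\ua(\eta))$. It shows that the derivative is at least $\sum_ii\big(\lambda_i-(1-i\sigma)_+\big)\dot a$. Here $\dot a=\alpha(1-\alpha)/(\sigma-\alpha)\geq\alpha$, and the sum runs over the moving coordinates, which include $1,\dots,k^*$. Each term is at least $i\alpha\lambda_i$. This is clear if $i\sigma\ge1$. Otherwise $\mu_i\le i\alpha$ gives $(i\sigma-\mu_i)\dot a\ge\alpha(i-\mu_i)\ge\alpha\lambda_i$. Therefore
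\begin{equation}\label{wallGain}
E(W(\ua(\eta)))\ge C_+\eta.
\end{equation}

If $d(\Delta(b))>0$, then \eqref{wallGain} contradicts (ii) for $b$ at time $\ua(\eta)$. Otherwise put $x=\Delta(b)-\oa(\eta)$. Since $h$ is non-decreasing, $x\ge(1-\alpha)\eta$. So \eqref{topWall} gives $E(b+x\e_1)\le\mu_1w_1\eta$. Apply Lemma \ref{corner} with this $x$, and with $\xi$ so near its lower bound that $C=\xi+\mu_1w_1<C_+$. Choose $y\in Y(\ua(\eta),q(\eta))$ with $\Xi_x(y)\le\xi\eta$, and put $b''=(b+x\e_1)\vee y$. Then $E(b'')\le C\eta$.

The vector $b''$ is unimodal above $\ua(\eta)$, has $\Delta(b'')\le\oa(\eta)$, and lies over the path from $y$ to $W(\ua(\eta))$. At points $z$ of this path with $z_1\ge b_1+x$, \eqref{reach} and \eqref{wallGain} give $E(z)\ge C_+\eta$. At the other points, Lemma \ref{corner} gives $E(z)>C\eta$, provided $\mu_1>0$. If $\lambda=\one$ there are no other points, since then $\Xi_x\le0$ and $q(\eta)=8\rho$. This contradicts (i), and completes the proof of Theorem \ref{MP}.\qed

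\appendix
\section{Admissible vectors, and sharpness}\label{app}
Throughout, $m=k-j$.

\subsection{Proof of Theorem \ref{main}}

\begin{lem}\label{family}
Let $\lambda\in[0,1]^n$ have gaps in $[0,\alpha]$. For each $j<k$ there are $u,v$ that satisfy \eqref{A1} with $k^*=k$ and \eqref{A2} with $j^*=j$. If $m=1$, they satisfy both conditions in full. If $\lambda_2=\dots=\lambda_{n-1}$, then $\lambda$ is $\alpha$-admissible.
\end{lem}

\begin{proof}
Put $\ell_i=\min(\lambda_i,1-\alpha)$ and $\ell'_i=1-\alpha-\ell_i=(\mu_i-\alpha)_+\le\mu_{i-1}$. Let $u=\sum\ell_i$ and $v=\sum\ell_i'$, with all sums over $j<i\le k$. Subtracting $1-\alpha$ removes at least one whole term from either sum. So
\[
S_0(u)\le\sum(i-j)\ell_i,\qquad S_0(v)\le\sum(k-i+1)\ell_i'.
\]
This proves the first assertion, with room at least $\sum(\mu_{i-1}-\ell'_i)$ in \eqref{A2}. If $m=1$, then $(u-i\alpha)_+\le\lambda_{k+i}$ and $(v-i\alpha)_+\le\mu_{j-i}$. This proves the second.

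Now let $\lambda_2=\dots=\lambda_{n-1}$. Then $u-\alpha\le m\lambda_2$, which gives \eqref{A1}. For \eqref{A2} we may assume $j\ge1$, so that $v\le m\mu_1$. The indices $1\le i<j$ cause no loss. The index $0$ loses at most $(m\Delta_1\lambda-\alpha)_+\le(m-1)\Delta_1\lambda$. At least $m-1$ indices in $(j,k]$ are $\ge3$, and each provides room $\min(\mu_2,\alpha)\ge\Delta_1\lambda$.
\end{proof}

Take $\lambda=(s,(s-\alpha)_+,(s-2\alpha)_+,\dots,(s-2\alpha)_+)$. Its sum is $\max\{s,\ 2s-\alpha,\ ns-(2n-3)\alpha\}$. This is less than $t$ as soon as $\alpha$ exceeds the right side of \eqref{mainBd}. So Theorem \ref{main} follows from Proposition \ref{crit}.

\subsection{Proof of Theorem \ref{further}}
For (a), we show that $\lambda_i=s-i\alpha$, $0\le i\le3$, is admissible when $7\alpha/2\le s\le1-\alpha/2$. This range is self-dual, so by Lemma \ref{family} only $(j,k)=(0,2)$ needs attention. Choose $v$ to give equality in \eqref{A2}, whose right side is $3-3s+\alpha$. Then $u$ is no larger than in Lemma \ref{family}, so \eqref{A1} holds for $k^*=2$. For $k^*=3$ we need $S_1(u)\le5s-11\alpha$. If $v\le1-\alpha$, then $u=3s-1-3\alpha$ and $S_1(u)=9s-4-9\alpha$. Otherwise $u=3s/2-2\alpha$ and $S_1(u)=3s-5\alpha$. Both values obey the required bound. Now apply Proposition \ref{crit}, and let $\alpha$ decrease to $(4s-t)/6$.

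For (b), let $c$ be a small absolute constant, let $\alpha$ be small, and put $D(l)=c\big(\alpha+\sqrt{\alpha l(1-l)}\big)$. Let $l_0=1$ and $l_{r+1}=(l_r-D(l_r))_+$. Then $l_R=0$ for some $R\lesssim\alpha^{-1/2}$. With $B=\lceil\alpha^{-3}\rceil$, let $\lambda_i$ descend linearly from $l_r$ to $l_{r+1}$ on $[B^{r+1},2B^{r+1}]$, and be constant between these intervals. Then $\lambda_0=1$ and $\sum\lambda_i\le2B^R$. By Proposition \ref{crit}, it remains to check that $\lambda$ is admissible. We may take $m\ge2$.

Only indices in $J=[j-m/\alpha,k+m/\alpha]$ can cause a loss in \eqref{A1} or \eqref{A2}. Let $r$ index the last descent that begins before $\max J$ (or $r=0$ if there is none), and put $l=l_r$ and $D=D(l)$. If $J$ meets an earlier descent, then $m\gtrsim\alpha B^{r+1}$. Hence $|\lambda_i-l|\le D$ on $J$, with at most $c\alpha m$ exceptions.

Let $x\in[0,1]$ be nearest to $(l-\alpha/2)/(1-\alpha)$, and put $u=(1-\alpha)mx$. This choice is self-dual, so we check only \eqref{A1}. We may assume $u>0$, and then $u\le m(l-\alpha/2)$. The function $x\binom{m+1}2-\sum_{i\ge0}(mx-i)_+$ is concave in $x$, vanishes at $0$ and $1$, and is $\gtrsim m^2$ at $\frac12$. So for an absolute $c_1>0$,
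\[
S_0(u)\le l\binom{m+1}2-c_1m^2\big(\alpha+l(1-l)\big).
\]
The losses from the variation of $\lambda$ add up to at most
\[
m^2D+\sum_{i\ge1}(mD-i\alpha)_++c\alpha m^2\lesssim c\,m^2\big(\alpha+l(1-l)\big).
\]
This is acceptable when $c$ is small.

\subsection{Lattice examples}
These follow Kaufman and Mattila \cite{KM}; see \cite{GHORT} for a related example in $\RR^3$. Let $\delta_l\to0$ rapidly. For integers $R_l\sim\delta_l^{-\beta}$ with $0<\beta<1$, the set
\[
A(R_l)=\{x\in[0,1]\colon\operatorname{dist}(x,R_l^{-1}\mathbb Z)\le\delta_l\text{ for all }l\}
\]
has dimension $\beta$ (see \cite[Example 4.7]{FaBook}).

Let $2\le k\le n$ and $0<(k-1)\alpha<s'<s$. Put $P_l=\lceil\delta_l^{-\alpha}\rceil$ and $Q_l=\lceil\delta_l^{(k-1)\alpha-s'}\rceil$, and let
\[
Z=\prod_{i=0}^{k-1}A(Q_lP_l^{k-1-i})\times\{0\}^{n-k},\qquad\gamma(\theta)=(1,\theta,\dots,\theta^{n-1}).
\]
Then $\dim Z\ge ks'-\binom k2\alpha$. For $\theta\in A(P_l)$, the set $Z\cdot\gamma(\theta)$ lies within $O(\delta_l)$ of $(Q_lP_l^{k-1})^{-1}\mathbb Z$ for every $l$. So it has dimension at most $s'$.

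Let $s'\to s$, and pass to subsets of $Z$. We find that for $t/k<s\le\min(2t/k,1)$, no bound smaller than $\frac{2(ks-t)}{k(k-1)}$ can hold for all sets of dimension $t$. The cases $k=2,3,4$ give $2s-t$, $s-t/3$ and $(4s-t)/6$. When $k=2$ the example works for every non-degenerate curve, because $\gamma_0(\theta)=(1,x(\theta),\dots)$ with $x$ bi-Lipschitz. This proves the sharpness statements in the introduction.

\end{document}
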